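\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{tikz}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}{Claim}
\newtheorem{question}{Question}
\newtheorem*{upward}{Upward Step}
\newtheorem*{rightreturn}{Right-Return Step}
\newtheorem*{leftreturn}{Left-Return Step}

\title{Extending Strings to a Counterexample to\\ Pach's Tangency Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A {\em string} is a simple arc in the plane, and a {\em tangency} is a point at which two strings meet without crossing. Pach conjectured that $n$ strings, every two having exactly one common point and no three having a common point, determine $O(n)$ tangencies. We disprove this conjecture by constructing such strings with $\Omega(n\log n)$ tangencies. We also show that there are $O(n^{4/3})$ tangencies even if disjoint pairs are allowed. In that setting the bound is best possible, and it improves the previous bound $O(n^{5/3})$.
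\end{abstract}

\section{Introduction}

A {\em string} is a simple arc in the plane. An isolated common point of two strings that is interior to both is either a {\em crossing} or a {\em tangency}; in the second case the strings {\em touch}. A set of strings is {\em $1$-intersecting} if every two of them have at most one common point, each common point is a crossing or a tangency, and no point is on three strings. It is {\em exactly $1$-intersecting} if, in addition, no two of its strings are disjoint.

Pach conjectured that an exactly $1$-intersecting set of $n$ strings has $O(n)$ tangencies (see \cite{AK24,AK26,GHK18}). Here we show that the conjecture is false. We also determine, up to a constant factor, the largest number of tangencies in a $1$-intersecting set.

There was good evidence for the conjecture. Gy\"orgyi, Hujter and Kisfaludi-Bak \cite{GHK18} proved it when the ends of the strings lie in a bounded number of faces, and Ackerman and Keszegh \cite{AK24} proved it for $x$-monotone strings. The analogous statement for pairwise intersecting pseudocircles is a theorem of Agarwal et al.\ \cite{ANPPSS04}.

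Once disjoint pairs are allowed, point--line incidences give examples with $\Omega(n^{4/3})$ tangencies. This goes back to Pach and Sharir \cite{PS91}, whose work gives an upper bound of $O(n^{4/3}\log^{2/3}n)$ for $x$-monotone strings. For arbitrary strings the gap has been polynomial. The bound $O(n^{7/4})$ follows from work of Keszegh and P\'alv\"olgyi \cite{KP23}. The best bounds we know of are recent ones of Ackerman and Keszegh \cite{AK26}: $O(n^{5/3})$ for $1$-intersecting sets, $O(n^{3/2})$ for exactly $1$-intersecting sets, and $O(n^{4/3}\log^{1/3}n)$ for $1$-intersecting sets of $x$-monotone strings.

Our first theorem refutes the conjecture.

\begin{theorem}\label{thm:lower}
If $n=2^d$ with $d\geq 2$, then there is an exactly $1$-intersecting set of $n$ strings having $\frac14 n\log_2 n$ tangencies.
\end{theorem}

The construction has a parallel in the work of Arroyo, Bensmail and Richter \cite{ABR21} on pseudolinear drawings. They prolong the ends of given strings until every two strings meet exactly once, and they identify the cycles, called obstructions, that prevent the ends from escaping to infinity. We also start with strings that have many disjoint pairs and prolong them until every pair meets. However, some ends have to stay where they are, since they supply the tangencies. The characterization in \cite{ABR21} shows that such an extension gives only linearly many tangencies unless it creates obstructions. Our extension leads the ends back among the other strings and leaves them trapped there.

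Trapped ends are also the difficulty in proving upper bounds. Strings in a disk with all their ends on its boundary behave like pseudolines, and their tangencies are easy to count. By cutting an arbitrary set of strings until most of the pieces are of this kind, we obtain our second theorem.

\begin{theorem}\label{thm:upper}
Every $1$-intersecting set of $n$ strings has $O(n^{4/3})$ tangencies.
\end{theorem}

This matches the lower bound from incidences, and it improves all three bounds quoted from \cite{AK26}. The plan of dividing the plane and applying a crude estimate in each part is that of Clarkson et al.\ \cite{CEGSW90}; divisions obtained from planar separators have recently been applied to incidence problems for curves \cite{Rdiv26}. To avoid a logarithmic loss, we make it more expensive to cut a string that still has an end inside the current disk.

Section \ref{sec:lower} first explains why obstructions are needed and then gives the construction for Theorem \ref{thm:lower}. In Section \ref{sec:upper} we derive Theorem \ref{thm:upper} from three lemmas, whose proofs are postponed to Section \ref{sec:lemmas}. Section \ref{sec:conclusions} describes what remains open.

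\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

All our sets of strings are finite, and any two strings have finitely many common points. The {\em underlying plane graph} $G(\Sigma)$ of such a set $\Sigma$ has the ends and the common points as its vertices, and the arcs between them as its edges. After a homeomorphism of the plane, we may assume that its edges are polygonal whenever this is convenient.

Following \cite{ABR21}, $\Sigma$ is in {\em general position} if each common point of two strings is a crossing or an end of one of them. We call $\Sigma$ {\em complete} if it is in general position, every two strings have exactly one common point, and no point is an end of two strings. Several strings may pass through one point. A {\em contact} is a pair $(\sigma,\tau)$ of distinct strings such that an end of $\sigma$ lies on $\tau$.

\begin{lemma}\label{lem:contacts}
If there is a complete set of $n$ strings with $c$ contacts, then there is an exactly $1$-intersecting set of $n$ strings with $c$ tangencies.
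\end{lemma}

\begin{proof}
Let $a$ be an end of $\sigma$ that lies on $k\geq1$ other strings. These $k$ strings pairwise cross at $a$. Hence we may choose coordinates in a small disk around $a$ so that they are lines $y=s_ix$ with distinct slopes, and $\sigma$ is the upward vertical radius.

For a small $\delta>0$, replace the line $y=s_ix$ by $y=s_ix-\delta s_i^2$, reconnecting it to its string near the boundary of the disk. The new lines are tangent to the parabola $y=x^2/(4\delta)$ at distinct points. They pairwise cross near $a$, and no three are concurrent. Redraw the beginning of $\sigma$ so that it follows the parabola through all $k$ points of tangency, and then returns to the vertical radius through the region above the parabola. The $k$ contacts at $a$ have become $k$ tangencies.

Do this at every such end. At each remaining point on three or more strings, these strings pairwise cross, and a similar perturbation separates the crossings.
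\end{proof}

\subsection{Complete sets without obstructions have few contacts}

This subsection is not needed for verifying the construction, but it shows what the construction has to do. A vertex $v$ of a cycle $C$ in $G(\Sigma)$ is a {\em rainbow} if the edges at $v$ that lie in the closed disk bounded by $C$ belong to different strings. An {\em obstruction} is a cycle with fewer than three rainbows.

\begin{theorem}[Arroyo, Bensmail and Richter \cite{ABR21}]\label{thm:ABR}
A set $\Sigma$ of strings in general position extends to an arrangement of pseudolines, every two crossing exactly once, if and only if $G(\Sigma)$ has no obstruction.
\end{theorem}

\begin{observation}\label{obs:linear}
A complete set of $n$ strings with no obstruction has $O(n)$ contacts.
\end{observation}

\begin{proof}
Extend the strings to pseudolines by Theorem \ref{thm:ABR}. Every two strings already meet, so the added parts meet no other pseudoline. Thus each end $a$ is on the boundary of an unbounded face. If $a$ lies on $k$ other strings, we perturb the $k+1$ pseudolines through $a$, as we did with the lines in Lemma \ref{lem:contacts}, so that this face has $k$ corners near $a$. By the zone theorem \cite{BEPY91}, applied to the line at infinity, the unbounded faces of an arrangement of $n$ pseudolines have $O(n)$ corners in total.
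\end{proof}

\subsection{Extending a set of strings with many contacts}

By Lemma \ref{lem:contacts}, the following statement implies Theorem \ref{thm:lower}.

\begin{theorem}
For each $d\geq2$, there is a complete set of $2^d$ strings with $d\,2^{d-2}$ contacts.
\end{theorem}

\begin{proof}
To each $w\in\{0,1\}^d$ we associate the point $(x_w,y_w)$, where
\[
x_w=\sum_{i=1}^d 4^{-i}w_i\qquad\text{and}\qquad y_w=\sum_{i=1}^d4^{i}w_i .
\]
This is the familiar drawing of the hypercube as a unit distance graph, with a hyperbola in place of the unit circle. Write $v\prec w$ if $x_v<x_w$ and $y_v<y_w$. Two vectors are {\em comparable} if $v\prec w$ or $w\prec v$. We call $w$ a {\em successor} of $v$ if it is obtained from $v$ by changing a single $0$ to $1$.

\begin{claim}\label{cl:gap}
Distinct vectors have distinct $x$-coordinates and distinct $y$-coordinates. If $v\prec w$, then $(x_w-x_v)(y_w-y_v)\geq 1$, with equality precisely when $w$ is a successor of $v$.
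\end{claim}

\begin{proof}
Let $i$ and $j$ be the first and last positions in which $v$ and $w$ differ. Summing geometric series gives $|x_w-x_v|>\frac23 4^{-i}$ and $|y_w-y_v|>\frac234^j$. If $i<j$, then the product of these two numbers exceeds $\frac{16}9$. If $i=j$, then the product is $1$, and $v\prec w$ holds exactly when $w$ is a successor of $v$.
\end{proof}

Let $E$ and $U$ be the sets of vectors with an even and an odd number of ones, respectively. For $u\in U$, consider the branch of a hyperbola
\[
H_u=\{(x,y)\;:\;x<x_u,\ (x_u-x)(y_u-y)=1\}.
\]

\begin{claim}\label{cl:hyperbolas}
Two branches $H_u$ and $H_v$ are disjoint if $u$ and $v$ are comparable. Otherwise they have exactly one common point, which is a crossing.
\end{claim}

\begin{proof}
Suppose that $x_u<x_v$. For $x<x_u$, the height of $H_u$ minus the height of $H_v$ is
\[
y_u-y_v-\frac{x_v-x_u}{(x_u-x)(x_v-x)} .
\]
As $x$ increases from $-\infty$ to $x_u$, this strictly decreases from $y_u-y_v$ to $-\infty$.
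\end{proof}

Choose an axis-parallel square $Q$ whose interior meets every branch and contains all the points $(x_w,y_w)$ and all the crossings between branches. We translate and scale the whole picture so that $Q=[0,1]^2$, keeping the notation $x_w$, $y_w$ and $H_u$.

For $u\in U$, let $\sigma_u=H_u\cap Q$. This string has ends $(0,b_u)$ and $(a_u,0)$, with $0<a_u,b_u<1$. Since the branches do not meet outside $Q$, their ends are ordered as their asymptotes:
\begin{equation}\label{eq:orders}
a_u<a_v\iff x_u<x_v,\qquad\qquad b_u<b_v\iff y_u<y_v .
\end{equation}
For $e\in E$, let $\sigma_e$ be the vertical segment from $(x_e,y_e)$ to $(x_e,1)$.

By Claim \ref{cl:gap}, $\sigma_e$ meets $\sigma_u$ if and only if $e\prec u$. The common point is the lower end of $\sigma_e$ if $u$ is a successor of $e$, and it is a crossing otherwise. For each position $i$, there are $2^{d-2}$ vectors $e\in E$ with $e_i=0$. Hence we have $d\,2^{d-2}$ contacts.

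It remains to make the disjoint pairs meet. We do this in three steps, all of which take place outside $Q$ (see Figure \ref{fig:extension}). Arrows denote straight segments.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=2.1]
\fill[gray!15] (0,0) rectangle (1,1);
\node at (0.15,0.15) {$Q$};
\draw[very thick,domain=0:0.5667,samples=80] plot (\x,{0.6-0.02/(0.6-\x)});
\draw[very thick] (0,0.5667)--(-0.433,0.5667)--(-0.433,3.433)--(0.6,3.433)--(0.6,2.6);
\draw[very thick] (0.5667,0)--(0.5667,-0.433)--(1.433,-0.433)--(1.433,1.433)--(0.6,1.433);
\node[left] at (-0.433,2) {$\sigma_u$};
\draw[blue] (0.4,0.5)--(0.4,2.5)--(1,2.5)--(2,2.4);
\draw[blue] (0.2,0.8)--(0.2,2.8)--(1,2.8)--(2,2.2);
\draw[blue] (0.8,0.3)--(0.8,2.3)--(1,2.3)--(2,2.8);
\fill[blue] (0.4,0.5) circle (0.025);
\fill[blue] (0.2,0.8) circle (0.025);
\fill[blue] (0.8,0.3) circle (0.025);
\end{tikzpicture}
\caption{An extended string $\sigma_u$, and the three places where a string $\sigma_e$ can meet it.}
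\label{fig:extension}
\end{figure}

\begin{upward}
For each $e\in E$, extend $\sigma_e$ along
\[
(x_e,1)\to(x_e,2+y_e)\to(1,2+y_e)\to(2,2+x_e).
\]
\end{upward}

Let $e,f\in E$ be distinct. The horizontal segment of $\sigma_e$ crosses the vertical segment of $\sigma_f$ exactly when $e\prec f$. Their last segments cross exactly when $e$ and $f$ are incomparable. There are no other common points, so $\sigma_e$ and $\sigma_f$ now meet once.

\begin{rightreturn}
For each $u\in U$, extend $\sigma_u$ along
\[
(a_u,0)\to(a_u,a_u-1)\to(2-a_u,a_u-1)\to(2-a_u,2-a_u)\to(x_u,2-a_u).
\]
\end{rightreturn}

These paths are nested, a larger $a_u$ giving a path closer to $Q$, and so they are pairwise disjoint. They lie in the region $x>0$, $y<2$. Only the last segment, whose height is between $1$ and $2$, can meet a string $\sigma_e$. It crosses $\sigma_e$ once if $x_e>x_u$, and misses it otherwise.

\begin{leftreturn}
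For each $u\in U$, extend $\sigma_u$ along
\[
(0,b_u)\to(b_u-1,b_u)\to(b_u-1,4-b_u)\to(x_u,4-b_u)\to(x_u,2+y_u).
\]
\end{leftreturn}

Each point of these paths has $x\leq0$ or $y>2$, so they avoid the paths of the Right-Return Step. The subpaths formed by their first three segments are nested and pairwise disjoint, and they avoid every $\sigma_e$.

The last segment for $u$ crosses the third segment for $v$ exactly when $x_u<x_v$ and $4-b_v<4-b_u$. By \eqref{eq:orders}, this means $u\prec v$. The only other segments that it meets are the horizontal segments of those $\sigma_e$ with $x_e<x_u$ and $y_e>y_u$, and it crosses each of these once.

We can now check the remaining pairs. For distinct $u,v\in U$, the strings $\sigma_u$ and $\sigma_v$ cross in $Q$ if $u$ and $v$ are incomparable (Claim \ref{cl:hyperbolas}), and in the Left-Return Step if they are comparable. For $e\in E$ and $u\in U$, the strings $\sigma_e$ and $\sigma_u$ meet
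\begin{itemize}
\item in $Q$, if $x_e<x_u$ and $y_e<y_u$;
\item in the Left-Return Step, if $x_e<x_u$ and $y_e>y_u$; and
\item in the Right-Return Step, if $x_e>x_u$.
\end{itemize}
In every case there is exactly one common point. All the ends are distinct, and the contacts are those counted above. Thus the extended set is complete and has $d\,2^{d-2}$ contacts.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

We state three lemmas about strings in a disk and deduce Theorem \ref{thm:upper} from them. The lemmas are proved in the next section.

Let $\Delta$ be a closed topological disk. A {\em system in $\Delta$} is a $1$-intersecting set $\Sigma$ of strings in $\Delta$ whose interiors avoid the boundary $\partial\Delta$. An end is {\em free} if it is not on $\partial\Delta$. A string is {\em loose} if it has a free end, and otherwise it is a {\em chord}. A chord separates $\Delta$ into two sides, and every string touching it lies in the closure of one side.

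The auxiliary curves that we draw avoid the vertices of $G(\Sigma)$ and meet the strings in finitely many points, all of them crossings. Given $W\geq1$, the {\em cost} of such a curve is its number of crossings with chords, plus $W$ times its number of crossings with loose strings.

A {\em cut} is a simple auxiliary curve that meets $\partial\Delta$ precisely in its two ends. It divides $\Delta$ into two disks and the strings into {\em pieces}. The pieces in each of the two disks form a system, and no new free ends are created.

\begin{lemma}\label{lem:cut}
Suppose that a system has $p\geq2$ free ends and $X$ intersecting pairs. Then there is a cut of cost at most $49Wp+32\sqrt X$ that leaves at most $3p/4$ free ends on each side.
\end{lemma}

\begin{lemma}\label{lem:loose}
In a system with $m$ chords and $p$ free ends, at most $m+5p^2$ tangencies involve a loose string.
\end{lemma}

\begin{lemma}\label{lem:chords}
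Suppose that $q$ chords are marked in a system of $m$ chords. Let $t\geq2$ and $h\geq1$ be integers with $t^h\geq2m$. Then at most $8h^2(m+t^2q)$ tangencies involve a marked chord.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
\setcounter{claim}{0}
Let $n\geq2$, and set $t=\lceil n^{1/12}\rceil$ and $W=t^2$. We begin with a disk that contains all $n$ strings in its interior, and so has $2n$ free ends. Whenever a disk has more than $n^{1/3}$ free ends, we divide it into two {\em children} using Lemma \ref{lem:cut}. The result is a binary tree of disks.

For a disk $\Delta$ of the tree, let $p_\Delta$, $m_\Delta$ and $X_\Delta$ be the numbers of free ends, chords and intersecting pairs in its system. Mark those chords of $\Delta$ that are pieces of loose strings of its parent, and let $q_\Delta$ be their number. The root has no chords.

\begin{claim}\label{cl:sums}
Summing over all disks of the tree, $\sum m_\Delta=O(n^{4/3})$ and $\sum Wq_\Delta=O(n^{4/3})$.
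\end{claim}

\begin{proof}
Say that $\Delta$ has {\em level} $i$ if
\[
(3/4)^{i+1}\,2n<p_\Delta\leq(3/4)^i\,2n .
\]
A child has a larger level than its parent. Therefore the disks of level $i$ have disjoint interiors. It follows that there are at most $(4/3)^{i+1}$ of them, that their values $p_\Delta$ add up to at most $2n$, and that their values $X_\Delta$ add up to at most $n^2$. By Lemma \ref{lem:cut} and the Cauchy--Schwarz inequality, the cuts made in the disks of level $i$ have total cost
\[
c_i=O\bigl(Wn+(4/3)^{i/2}\,n\bigr).
\]
Every disk has more than $n^{1/3}/4$ free ends, so every level that occurs satisfies $(4/3)^i<8n^{2/3}$. Hence $\sum_ic_i=O(Wn\log n+n^{4/3})=O(n^{4/3})$.

A marked chord has an end at which the cut of its parent crosses a loose string. Such a crossing costs $W$ and is an end of two pieces. Thus $\sum Wq_\Delta\leq2\sum_ic_i$, proving the second estimate.

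Both ends of a chord in a disk of level $i$ are crossings with cuts made at smaller levels. Each of these crossings is an end of at most two chords in disks of level $i$. So these disks contain at most
\[
\sum_{j<i}c_j=O\bigl(iWn+(4/3)^{i/2}\,n\bigr)
\]
chords. The sum over all levels is $O(Wn\log^2n+n^{4/3})=O(n^{4/3})$.
\end{proof}

Each tangency lies in the disks of one path from the root to a leaf, and in each of them it is a tangency between two pieces.

First consider the tangencies for which one of the two pieces in the leaf is loose. A leaf has $p_\Delta\leq n^{1/3}$, so the sum of $p_\Delta^2$ over the leaves is at most $2n^{4/3}$. By Lemma \ref{lem:loose} and Claim \ref{cl:sums}, there are $O(n^{4/3})$ such tangencies.

For every other tangency, there is a first disk on its path in which both pieces are chords. This disk is not the root, and at least one of the two chords is marked. Since $m_\Delta=O(n^{4/3})$, there is an absolute constant $h$ such that $t^h\geq 2m_\Delta$ for every $\Delta$. By Lemma \ref{lem:chords} and Claim \ref{cl:sums}, the number of these tangencies is at most
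\[
8h^2\sum_\Delta(m_\Delta+Wq_\Delta)=O(n^{4/3}).\qedhere
\]
\end{proof}

\section{Proof of Lemmas \ref{lem:cut}, \ref{lem:loose} and \ref{lem:chords}}\label{sec:lemmas}

The {\em faces} of a system $\Sigma$ in $\Delta$ are the components of $\Delta\setminus\bigcup\Sigma$. To prove Lemma \ref{lem:cut}, we show that $\partial\Delta$ can be reached cheaply from every face, and then use the fundamental cycle argument of Lipton and Tarjan \cite{LT79}. The first claim below is related to an edge insertion result of Kyn\v{c}l et al.\ \cite{KPRT15}, and the second to Welzl's packing argument for line arrangements \cite{W92}.

\begin{proof}[Proof of Lemma \ref{lem:cut}]
\setcounter{claim}{0}
Let $\Sigma$ be the system, and let $z$ be a point in one of its faces.

\begin{claim}\label{cl:six}
For each $\Sigma'\subseteq\Sigma$, there is a curve from $z$ to $\partial\Delta$ that crosses every string of $\Sigma'$ at most six times.
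\end{claim}

\begin{proof}
Form a graph whose nodes are the strings and the faces of $\Sigma'$. Two strings are adjacent if they meet, and a string is adjacent to each face incident with one of its edges. This graph is connected. Take a shortest path $P$ from the face containing $z$ to a face meeting $\partial\Delta$. As $P$ is shortest, each string meets at most three other strings that are on $P$.

Two strings that are consecutive on $P$ are incident with a common face. Moreover, we can move between any two faces incident with a string $\sigma$ by following the boundary of a thin neighbourhood of $\sigma$. This move crosses only strings that meet $\sigma$, each at most twice, and it does not cross $\sigma$. Making one such move for each string on $P$, and stopping when we first reach $\partial\Delta$, gives the required curve.
\end{proof}

\begin{claim}\label{cl:depth}
There is a curve from $z$ to $\partial\Delta$ of cost at most $R=24Wp+16\sqrt X$.
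\end{claim}

\begin{proof}
Let $r$ be the least cost of such a curve. We may assume that $r>24Wp$. Call a chord {\em near} if it is incident with a face that can be reached from $z$ at cost less than $r/2$, and let $k$ be the number of near chords.

Apply Claim \ref{cl:six} to the set $\Sigma'$ consisting of the near chords and the at most $p$ loose strings. With respect to $\Sigma$, the resulting curve costs at least $r$. Its shortest initial portion of cost at least $r/2$ crosses only strings of $\Sigma'$. Therefore $r/2\leq6(k+Wp)$, and so $k\geq r/24$.

Now let $\sigma$ be a near chord, and suppose that it meets $s$ other chords. We can go from $z$ to a face incident with $\sigma$, and then walk beside $\sigma$ to $\partial\Delta$. This shows that $r<r/2+2s+2Wp$, and so $s>r/5$.

Summing over the near chords gives $2X\geq r^2/120$. Hence $r\leq16\sqrt X$.
\end{proof}

Let $G$ be the plane graph formed by $G(\Sigma)$ and $\partial\Delta$. We make $G$ connected by adding edges inside faces, each joining two new vertices that subdivide existing edges. Crossing an added edge or an edge of $\partial\Delta$ costs nothing. Then $G$ has maximum degree at most $4$, and the free ends are vertices of degree $1$.

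In the dual of $G$, let $T^*$ be a spanning tree of cheapest paths from the face outside $\Delta$. By Claim \ref{cl:depth}, each of these paths costs at most $R$. The edges of $G$ not crossed by $T^*$ form a spanning tree $T$ of $G$.

Choose a vertex $v$ such that each component of $T-v$ has at most $p/2$ free ends. Some component has at least $p/4$ of them: either $v$ is not a free end and there are at most four components, or $v$ is a free end and $p=2$. Let $f$ be the edge joining $v$ to this component. Each component of $T-f$ has at most $3p/4$ free ends.

The edge dual to $f$ forms a cycle with $T^*$, and this cycle separates the two components of $T-f$. Take the edge dual to $f$ together with the two paths of $T^*$ from the root to its ends. Replace the common initial part of these paths, if there is one, by two close parallel copies. The portion of the resulting curve inside $\Delta$ is a cut. It separates the free ends in the same way as the cycle does, and it costs at most $2R+W\leq49Wp+32\sqrt X$.
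\end{proof}

In the next two proofs we use the fact that any tangency can be removed by pulling the two strings slightly apart, without affecting the other common points.

\begin{proof}[Proof of Lemma \ref{lem:loose}]
We first show that at most four chords touch both of two disjoint strings $\sigma$ and $\sigma'$. We may shorten $\sigma$ and $\sigma'$ so that they avoid $\partial\Delta$, and we may remove all tangencies between chords. If five chords touch both strings, then three of them, say $\beta_1$, $\beta_2$ and $\beta_3$, are as in one of the following cases.

\medskip\noindent{\bf Case 1.} {\em Each $\beta_i$ has $\sigma$ and $\sigma'$ on the same side.}

Let $\beta_i'$ be the subarc of $\beta_i$ between its tangencies with $\sigma$ and $\sigma'$, slightly prolonged at both ends. For $j\neq i$, these two tangencies are strictly on the same side of $\beta_j$. As $\beta_i$ and $\beta_j$ cross at most once, $\beta_j$ misses $\beta_i'$. The set
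\[
Z=\partial\Delta\cup\bigcup_{i=1}^3(\beta_i\setminus\beta_i')
\]
is connected, because no $\beta_i$ has a free end, and it avoids $\sigma$ and $\sigma'$. Each of the three disjoint arcs $\beta_i'$ is attached to each of $\sigma$, $\sigma'$ and $Z$, and crosses none of them. Replacing each of the six tangencies by a short edge, we obtain a plane graph with a $K_{3,3}$ minor, a contradiction.

\medskip\noindent{\bf Case 2.} {\em Each $\beta_i$ has $\sigma$ and $\sigma'$ on different sides.}

Each $\beta_i$ has points strictly on both sides of the other two chords, so the three chords pairwise cross. They divide $\Delta$ into seven faces, as three lines in general position do. The strings $\sigma$ and $\sigma'$ lie in the closures of two faces that are separated by all three chords. In every such pair of faces, one has edges on only two of the chords. This is impossible, since both strings touch all three.

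\medskip
Now let $\sigma$ and $\sigma'$ be any two loose strings. If they touch, we pull them apart. If they cross, we delete from $\sigma$ a short arc around the crossing, leaving two strings disjoint from $\sigma'$. In all cases, at most eight chords touch both $\sigma$ and $\sigma'$.

Let $d_\beta$ be the number of loose strings touching the chord $\beta$. There are at most $p$ loose strings, so
\[
\sum_\beta d_\beta\leq m+\sum_\beta\binom{d_\beta}2\leq m+8\binom p2 .
\]
Adding the at most $\binom p2$ tangencies between loose strings proves the lemma.
\end{proof}

The last proof combines planarity with the decomposition by digits that is used in range trees.

\begin{proof}[Proof of Lemma \ref{lem:chords}]
\setcounter{claim}{0}
Call a pair $(A,B)$ of disjoint sets of chords {\em separated} if each chord of $A$ has all the chords of $B$ on one closed side, and each chord of $B$ has all the chords of $A$ on one closed side.

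\begin{claim}\label{cl:planar}
If $(A,B)$ is separated, then there are at most $2(|A|+|B|)$ tangencies between $A$ and $B$.
\end{claim}

\begin{proof}
Discard the chords outside $A\cup B$, remove the tangencies within $A$ and within $B$, and discard the chords that are left with no tangency. Shorten each remaining chord to a subarc slightly longer than the smallest one containing all its tangencies.

Let $\alpha,\alpha'\in A$ be distinct. The tangencies of $\alpha$ lie on chords of $B$, so they are all strictly on the same side of $\alpha'$. As $\alpha$ and $\alpha'$ cross at most once, the subarc of $\alpha$ misses $\alpha'$. The same holds in $B$. Thus no two subarcs cross.

Replacing each tangency by a short edge and contracting the subarcs shows that the graph of touching pairs is planar. It is also simple and bipartite, and the claim follows from Euler's formula.
\end{proof}

Number the ends of the chords $0,\ldots,2m-1$ along $\partial\Delta$. Let $\alpha$ be a marked chord with ends $a<a'$, and let $\beta$ be another chord with ends $b<b'$. These chords do not cross exactly when one of the following conditions holds:
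\[
a'<b;\qquad b'<a;\qquad b<a\text{ and }a'<b';\qquad a<b\text{ and }b'<a' .
\]
Each condition determines the side of either chord on which the other lies. Consequently, if all the pairs in a nonempty product $A\times B$ satisfy the same condition, then $(A,B)$ is separated.

Write the numbers of the ends with $h$ digits in base $t$, and consider a single comparison, say $a<b$. For each nonempty word $w$ of at most $h$ digits, let $B_w$ be the set of chords $\beta$ for which $b$ begins with $w$. Let $A_w$ be the set of marked chords $\alpha$ for which $a$ begins with a word obtained from $w$ by decreasing its last digit. The pairs satisfying $a<b$ are exactly those in $\bigcup_wA_w\times B_w$. Each chord is in $h$ of the sets $B_w$, and each marked chord is in at most $ht$ of the sets $A_w$. The other comparisons are treated in the same way, with the last digit increased when the end of $\alpha$ is to be the larger one.

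For a condition with two comparisons, we intersect each product for the first with each product for the second. Over all four conditions, we obtain separated pairs $(A,B)$ that cover all the tangencies involving a marked chord. Each chord occurs in $B$ for at most $4h^2$ of these pairs, and each marked chord occurs in $A$ for at most $4h^2t^2$ of them. Claim \ref{cl:planar} now gives the bound $8h^2(m+t^2q)$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusions}

Theorem \ref{thm:lower} gives $\Omega(n\log n)$ tangencies for every large $n$. Indeed, if $2^{d-1}<n\leq2^d$, we keep any $n$ of the strings $\sigma_w$ that include all those with $w_d=0$.

For $1$-intersecting sets, the largest number of tangencies is $\Theta(n^{4/3})$, by Theorem \ref{thm:upper} and the examples from incidences. For exactly $1$-intersecting sets we have shown that it is superlinear, but we have not found its order: it lies between $\Omega(n\log n)$ and $O(n^{4/3})$.

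Our extension relies on Claim \ref{cl:gap}, which says that the points $(x_e,y_e)$ on or below a branch $H_u$ are exactly those in a quadrant. The strings that $\sigma_u$ still has to meet are therefore described by comparisons of coordinates, and its two ends suffice to reach them. We do not know how to carry out a similar extension for configurations with polynomially more incidences.

\begin{question}
Does every exactly $1$-intersecting set of $n$ strings have $O(n\log n)$ tangencies, or at least at most $n^{1+o(1)}$?
\end{question}

Observation \ref{obs:linear} concerns only tangencies that come from contacts. It suggests a form of Pach's conjecture that may still be true.

\begin{question}
Suppose that pulling apart all the tangencies of an exactly $1$-intersecting set of $n$ strings leaves a set with no obstruction. Must the number of tangencies be $O(n)$?
\end{question}

\end{document}
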